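# Sharp extinction and switching times for non-reversible Markov population processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A density-dependent Markov population process stays near a stable equilibrium for an exponentially long time, until it dies out or switches to another attractor. We find the exact asymptotics of the mean of this time, prefactor included, in every dimension. We assume neither reversibility nor an explicit invariant measure, and the optimal path need not be unique or nondegenerate. This gives an Eyring–Kramers law for bistable population processes. It also shows that the mean persistence time of the multigroup SIS epidemic is $Cn^{-1/2}e^{nS}(1+O(1/n))$.

## 1. Introduction

Socoll and Barbour [SB1, SB2] approximate the equilibrium law of a one-dimensional population process of size $n$, in total variation and locally. Barbour, Luczak and Xia [BLX] treat $d$ dimensions, with total variation error $O(n^{-1/2}\log n)$. In most population models the equilibrium is temporary, and the basic question is how long it lasts. Answering it requires estimates of exponentially small probabilities with small *relative* error.

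The best previous results known to me are these.

* **One dimension.** Sharp asymptotics are known for birth–death chains, which are reversible. See Andersson and Djehiche [AD], Chazottes, Collet and Méléard [CCM1], and, for the bistable case, Hou, Yan and Zhou [HYZ].
* **Extinction with several types.** General results concern only the exponential order [CCM2, CMM]. Clancy [Cl] finds the exponent for special multigroup SIS models. Ball and Clancy [BC] derive prefactors under reversibility-type conditions. Formal WKB calculations are surveyed in [AM].
* **Switching through a saddle.** Non-reversible Eyring–Kramers laws have been proved when the invariant measure is an explicit Gibbs measure [LaS, LeS, BLM]. For general diffusions, Bouchet and Reygner [BR] derived a formula by formal arguments. They assume that the quasipotential is smooth along the optimal path, with a nondegenerate Hessian at the saddle. The non-Gibbsian result [LMN] concerns exit through a noncharacteristic boundary.

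We prove the sharp law for non-reversible jump processes in both the extinction and the switching problems. We determine the quasi-equilibrium only near the stable point. We determine the probability of escape by working backwards from the end of the optimal path. An exact flux identity then joins the two, so no regularity of the quasipotential is needed at the saddle or the extinct state.

Several ideas are borrowed. Time reversal and the regularity of the quasipotential were used for invariant densities of diffusions by Day, Darden and Mikami [Da, DD, Mi]. The error-function ansatz at a saddle is in the spirit of [BLM]. The flux identity is the conservation of reactive current [MSV].

## 2. Setting and results

Let $E\subset\mathbb R_+^d$ be a closed convex polyhedron with nonempty interior $E^\circ$. Let $J\subset\mathbb Z^d$ be finite and generate $\mathbb Z^d$ as a semigroup, and let $\lambda_j\in C^\infty(\mathbb R^d)$ for $j\in J$. The chain $X$ on $E\cap n^{-1}\mathbb Z^d$ jumps from $x$ to $x+j/n$ at rate $n\lambda_j(x)$. We let $n\to\infty$ through values for which no jump of positive rate leaves $E$. Write $\mathcal L$ for the generator, $\mathcal L^*$ for its adjoint, and
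$$F(x)=\sum_j j\lambda_j(x),\qquad H(x,p)=\sum_j\lambda_j(x)(e^{j\cdot p}-1).$$
The letters $\kappa,C$ denote positive constants that may change from line to line. We assume:

* **(A1)** On each compact subset of $E$, $\lambda_j(x)\ge\kappa\operatorname{dist}(x,E\setminus E^\circ)$. If $j$ points out of a facet of $E$, then $\lambda_j$ vanishes on that facet's hyperplane.
* **(A2)** $F(c)=0$ at a point $c\in E^\circ$, and $DF(c)$ is Hurwitz (its eigenvalues have negative real parts).
* **(A3)** For some $\omega\in(0,\infty)^d$, $H(x,\omega)\le-1$ for all $x\in E$ outside a compact set. This is vacuous if $E$ is bounded.

Let $D\subset E$ be the basin of attraction of $c$ for $\dot x=F(x)$. Boundaries and interiors of subsets are taken relative to $E$. The action of a path is
$$\mathcal I(\gamma)=\int L(\gamma,\dot\gamma)\,dt,\qquad L(x,v)=\sup_p\{p\cdot v-H(x,p)\}.$$
Let $I(x,y)$ be its infimum over paths in $E$ from $x$ to $y$ of any finite duration. Put
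$$V(x)=I(c,x),\qquad U(x)=\inf_{y\in E\setminus D}I(x,y),\qquad S=U(c).$$
Then $V+U\ge S$. We study the hitting time $\tau$ of a set $B$ in two situations.

**(Ext) Extinction.** Near $0$, $E$ coincides with $\mathbb R_+^d$. All $\lambda_j(0)=0$, and $-e_i\in J$ for each $i$. The matrix $DF(0)$ is irreducible with a positive eigenvalue, and $D=E\setminus\{0\}$. We put $s=0$ and $B=\{0\}$. Let $q\in(0,1)^d$ be the vector of extinction probabilities of the branching process in which a type $i$ individual is replaced by $e_i+j$ at rate $\partial_i\lambda_j(0)$.

**(Sad) Saddle.** The set $B$ is closed and disjoint from $\overline D$. There is a hyperbolic equilibrium $s\in E^\circ$ with exactly one unstable eigenvalue $\mu>0$. One branch of its unstable manifold lies in $D$, and the other enters $\operatorname{int}B$. Every orbit enters $\operatorname{int}B$ or has a limit point in $\overline D\cap E^\circ$. Finally, $V>V(s)$ on $\partial D\setminus\{s\}$.

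In both cases $S=V(s)$. Fix a small $\delta>0$ and set
$$N_\delta=\{V\le\delta\},\qquad \Sigma=\{V=\delta\},\qquad M=\{x\in\Sigma:V(x)+U(x)=S\}.$$
Every path from $c$ to $E\setminus D$ crosses $\Sigma$, so $M$ is nonempty. We prove that $V$ is smooth near $c$, and that $U$ is smooth near $M$ and along the optimal paths issuing from there. Define
$$\begin{aligned}u&=H_p, & f_V&=\operatorname{tr}H_{xp}+\tfrac12\operatorname{tr}(H_{pp}\nabla^2V) &&\text{at }(x,\nabla V(x)),\\ v&=H_p, & f_U&=\tfrac12\operatorname{tr}(H_{pp}\nabla^2U) &&\text{at }(x,-\nabla U(x)).\end{aligned}$$
For $x$ near $M$, let $x_t$ start at $x_0=x$ and follow $u$ for $t<0$ and $v$ for $t>0$. This path runs from $c$ to $s$. For $x\in M$ it has action $S$ and is called an *instanton*. Put
$$a(x)=\sqrt{\det\nabla^2V(c)}\;e^{-\int_{-\infty}^0f_V(x_t)dt},\qquad b(x)=\begin{cases}e^{-\int_0^\infty f_U(x_t)dt}&\text{(Ext)},\\[2pt] \displaystyle\lim_{T\to\infty}\frac{e^{-\int_0^Tf_U(x_t)dt}}{\sqrt{2U(x_T)}}&\text{(Sad)}.\end{cases}$$
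Both functions will be shown to be smooth and positive. Let $\epsilon_n=1$ in case (Ext) and $\epsilon_n=(2\pi n)^{-1/2}$ in case (Sad). Let $c_n$ be a lattice point nearest to $c$, and put $T_n=\mathbb E_{c_n}\tau$.

**Theorem 1.** *Assume (A1)–(A3) and either (Ext) or (Sad).*

*(a) For any sufficiently small neighbourhood $\Sigma'$ of $M$ in $\Sigma$,*
$$\frac1{T_n}\sim\epsilon_n\Big(\frac n{2\pi}\Big)^{d/2}\int_{\Sigma'}a\,b\,\frac{v\cdot\nabla V}{|\nabla V|}\,e^{-n(V+U)}\,d\Sigma .$$

*(b) Suppose that $\nabla^2(V+U)$ has rank $d-1$ on $M$, and let $\det'$ denote the product of nonzero eigenvalues. Then $M$ is finite. With*
$$\Lambda=\sum_{x\in M}\frac{a(x)\,b(x)\,|v(x)|}{\sqrt{\det'\nabla^2(V+U)(x)}},$$
*we have*
$$T_n=\frac1\Lambda\sqrt{\frac{2\pi}n}\,e^{nS}\big(1+O(\tfrac1n)\big)\quad\text{(Ext)},\qquad T_n=\frac{2\pi}\Lambda\,e^{nS}\big(1+O(\tfrac1n)\big)\quad\text{(Sad)}.$$
*The last factor has a complete asymptotic expansion in powers of $1/n$.*

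*(c) If the rates are real analytic, then, without any rank condition, $T_n\sim Cn^{r}(\log n)^{-m}e^{nS}$ for some $C>0$, rational $r$ and integer $m\ge0$.*

*(d) Uniformly for starting points $x$ in compact subsets of $D$, $\mathbb E_x\tau=T_n(1+O(e^{-\kappa n}))$ and $\tau/T_n\Rightarrow\mathrm{Exp}(1)$. In case (Ext), $\mathbb E_{z/n}\tau\sim(1-\prod_iq_i^{z_i})T_n$ for fixed $z\in\mathbb Z_+^d\setminus\{0\}$. In case (Ext) with $E$ bounded, $\mathbb E_\nu\tau=T_n(1+O(e^{-\kappa n}))$ for any quasi-stationary distribution $\nu$.*

The Hessians along an instanton solve the Riccati equation (9.1), so $\Lambda$ is determined by ordinary differential equations. For $d=1$ and $J=\{\pm1\}$, part (b) recovers the formulas of [AD] and [HYZ]. For example, $\lambda_1=Rx(1-x)$ and $\lambda_{-1}=x$ give $\Lambda=(R-1)^2/R$.

The next theorem is purely local. Let $g(x)$ be the expected time spent at $x$ during an excursion from $c_n$, ended on return to $c_n$ or on hitting $B$. If $B=\emptyset$ and $c_n$ is positive recurrent, then $g$ is proportional to the equilibrium distribution.

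**Theorem 2.** *Assume only that the rates are smooth and positive near $c$, that (A2) holds, and that $B$ avoids a neighbourhood of $c$. There are smooth functions $a_0=a,a_1,\dots$ such that, for small $\delta$ and every $K$, uniformly over lattice points $x\in N_{2\delta}$,*
$$\frac{g(x)}{g(N_{2\delta})}=\frac{e^{-nV(x)}}{(2\pi n)^{d/2}}\Big(\sum_{k<K}\frac{a_k(x)}{n^k}+O(n^{-K})\Big).$$

By Taylor expansion at $c$, this law differs from the discrete normal by $O(n^{-1/2})$ in total variation and by $O(n^{-(d+1)/2})$ pointwise. So for smooth rates and bounded jumps, the logarithmic factors of [BLX] and [SB2] are absent.

In the following two corollaries, nothing needs to be checked about optimal paths.

**Corollary 3 (multigroup SIS).** *Let $E=\prod_i[0,m_i]$, with each $nm_i$ an integer, and let*
$$\lambda_{e_i}=(m_i-x_i)\sum_k\beta_{ik}x_k,\qquad\lambda_{-e_i}=\varrho_ix_i,\qquad\varrho_i>0.$$
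*Suppose that $\beta$ is nonnegative and irreducible with positive diagonal, and that $DF(0)$ has a positive eigenvalue. Then (Ext) and the rank condition hold. Hence $T_n=\Lambda^{-1}\sqrt{2\pi/n}\,e^{nS}(1+O(1/n))$.*

**Corollary 4 (bistable systems).** *Assume (A1)–(A3). Suppose that every orbit converges to one of three hyperbolic equilibria in $E^\circ$: two sinks $c,c'$, and a saddle $s$ with one unstable direction, whose branches tend to $c$ and $c'$. Then (Sad) holds for any small closed ball $B$ about $c'$.*

## 3. Standard tools

### The action

By convex duality, with $\operatorname{Ent}(w|\lambda)=w\log(w/\lambda)-w+\lambda$,
$$L(x,v)=\min\Big\{\sum_j\operatorname{Ent}(w_j|\lambda_j(x)):\ w_j\ge0,\ \sum_jjw_j=v\Big\}.\tag{3.1}$$
The paths of zero action are the orbits of $F$.

The first two facts below hold for bounded Lipschitz nonnegative rates, with no positivity assumption ([DEW, Theorem 1.1]; [SW, Chapter 5]). We use them only up to exit from compact sets, so we may truncate the rates.

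**(L1)** On $[0,T]$ the action is lower semicontinuous. Paths of bounded action starting in a compact set form a precompact family.

**(L2)** If $x_n\to x$ and $\mathcal F$ is a closed set of paths on $[0,T]$, then
$$\limsup n^{-1}\log\mathbb P_{x_n}(X\in\mathcal F)\le-\inf\{\mathcal I(\gamma):\gamma\in\mathcal F,\ \gamma(0)=x\}.$$

**(L3)** The least action needed to stay in a compact set $Q\subset D\setminus\{c\}$ for time $T$ tends to infinity with $T$. Indeed, all orbits leave $Q$ within a fixed time, so by (L1) each interval of that length costs a fixed amount.

**(L4)** If $H(x,\nabla f)=0$ along $\gamma$, then $\mathcal I(\gamma)$ is at least the increment of $f$. Equality holds exactly when $\dot\gamma=H_p(\gamma,\nabla f)$. This is Fenchel's inequality.

**(L5)** The functions $I,V,U$ are continuous, $U\le S$, and $V$ has compact sublevel sets.

To see (L5), let $|x-y|\le r$, and join $x$ to $y$ by two segments through $x+r(c-x)$, each traversed in time $r$. By (A1) and (3.1) this costs $O(r\log(1/r))$, locally uniformly, which gives continuity. Following the flow gives $U\le S$. By (A3), $L(x,v)\ge\omega\cdot v$ outside a compact set, so $V\ge\omega\cdot x-C$.

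### Probability

We write *w.o.p.* for "with probability $1-O(e^{-\kappa n})$". Suppose a chain $Y$ has jumps $j/n$ at rates $n(\rho_j+o(1))$, uniformly in a compact region, with $\rho_j$ Lipschitz. Stop it on leaving that region, and put $R=\sum_j j\rho_j$.

**(P1)** Over a fixed time, $Y$ follows the orbit of $R$ to any fixed accuracy w.o.p. This is the usual exponential martingale and Gronwall estimate.

**(P2)** Suppose $f$ is smooth and $R\cdot\nabla f<0$ on a compact set. Then w.o.p., during a time polynomial in $n$, $f(Y)$ never increases by a given fixed amount during a stay in that set. Indeed, $e^{\kappa nf(Y)}$ is a supermartingale there for small $\kappa$, and the expected number of jumps is polynomial.

**(P3)** A hitting time whose mean is at most $t$ from every state is at most $nt$ w.o.p. This follows from Markov's inequality and the Markov property.

**(P4)** Let $\mathcal A$ be $\mathcal L$ or $\mathcal L^*$, with off-diagonal entries $\mathcal A(x,y)$. Suppose that $f\ge0$ and $\psi>0$, and that $\mathcal Af=0$ and $|\mathcal A\psi|\le\varepsilon\psi$ on a finite set. Let $Y$ have rates $\mathcal A(x,y)\psi(y)/\psi(x)$, and let $\sigma$ be its exit time from that set. If $\varepsilon T\le1$, then
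$$(f/\psi)(x)=(1+O(\varepsilon T))\,\mathbb E_x(f/\psi)(Y_{\sigma\wedge T}).$$
Indeed, $(f/\psi)(Y_t)\exp\int_0^t(\mathcal A\psi/\psi)(Y_r)\,dr$, stopped at $\sigma$, is a martingale.

### Analysis

**(T1)** Let $v$ be a smooth vector field on a forward invariant open set, all of whose orbits $x_t$ converge to a hyperbolic sink $z$ in that set. Let $k,f$ be smooth. Suppose that $k(z)>0$, or that $k(z)=f(z)=0$. Then $v\cdot\nabla y-ky=f$ has the smooth solution
$$y(x)=-\int_0^\infty f(x_t)\,e^{-\int_0^tk(x_r)dr}\,dt.$$
If $k(z)=0$, then $e^{-\int_0^\infty k(x_t)dt}$ is a smooth solution of the homogeneous equation. Smoothness holds because all derivatives of $x\mapsto x_t$ decay exponentially, locally uniformly.

**(T2)** If $A\in C_c^\infty$ and $\Psi\ge0$ is smooth near its support, then for every $K$,
$$\sum_{x\in n^{-1}\mathbb Z^d}Ae^{-n\Psi}=n^d\int Ae^{-n\Psi}+O(n^{-K}).$$
Indeed, $|\nabla\Psi|^2\le C\Psi$, so the $k$-th derivatives of the summand are $O(n^{k/2})$. Poisson summation gives the claim.

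## 4. Optimal paths

**Lemma 5.** *(i) For some $\delta_0>0$, $V$ is smooth on $N_{\delta_0}$, with $H(x,\nabla V)=0$ and $\nabla^2V(c)>0$. The field $-u$ has a hyperbolic sink at $c$, and $f_V(c)=0$. Both $F\cdot\nabla V$ and $-u\cdot\nabla V$ are at most $-\kappa|x-c|^2$ on $N_{\delta_0}$.*

*(ii) Near $s$ in $\mathbb R^d$ there is a smooth $W$ with $W(s)=0$ and $H(x,-\nabla W)=0$, such that $v=H_p(x,-\nabla W)$ has a hyperbolic sink at $s$. Moreover:*

* *In case (Ext), $\ell:=\nabla W(0)=(-\log q_i)_i$, and $\ell\cdot Dv(0)x\le-\kappa|x|$ on $\mathbb R_+^d$.*
* *In case (Sad), $W=\theta^2/2$ with $\theta$ smooth. The vector $\ell:=\nabla\theta(s)$ satisfies $DF(s)^T\ell=\mu\ell$ and $\ell\cdot H_{pp}(s,0)\ell=2\mu$. Near $s$ we have $D=\{\theta<0\}$, and $F$-orbits from $\{\theta>0\}$ enter $\operatorname{int}B$.*

*Proof.* The stable and unstable manifolds of a hyperbolic equilibrium of Hamilton's equations are smooth and Lagrangian, and $H$ is constant on them. If such a manifold projects regularly onto $x$-space, it is locally the graph of a gradient.

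(i) Put $A=DF(c)$, and let $G>0$ solve $AG+GA^T+H_{pp}(c,0)=0$. The unstable space at $(c,0)$ is $\{x=Gp\}$. This gives a solution $V_0$ of $H(x,\nabla V_0)=0$ with $V_0(c)=0$, $\nabla V_0(c)=0$ and Hessian $G^{-1}$. For this solution,
$$Du(c)=-GA^TG^{-1},\qquad f_V(c)=\operatorname{tr}A+\tfrac12\operatorname{tr}(H_{pp}G^{-1})=0.$$
The two inequalities follow from strong convexity of $H(x,\cdot)$, which vanishes at $0$ and at $\nabla V_0$. By (L4), leaving $\{V_0\le\delta_0\}$ costs at least $\delta_0$, and $V=V_0$ on that set.

(ii) In case (Ext), the function $p\mapsto H_{x_i}(0,p)=\sum_j\partial_i\lambda_j(0)(e^{j\cdot p}-1)$ vanishes at $0$. It also vanishes at $-\ell$, by the fixed point equation for $q$. So $(0,-\ell)$ is an equilibrium. Its linearization is block triangular, with diagonal blocks $\hat A$ and $-\hat A^T$, where
$$\hat A_{ki}=\sum_jj_k\,\partial_i\lambda_j(0)\,e^{-j\cdot\ell}.$$
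By (A1), the off-diagonal entries of $\hat A$ are nonnegative and $\partial_i\lambda_{-e_i}(0)>0$. Strict convexity on the segment from $-\ell$ to $0$ gives $(\hat A^T\ell)_i<0$ for each $i$. Hence $\hat A$ is Hurwitz. The unstable space is $\{x=0\}$, so the stable manifold is a graph, and $Dv(0)=\hat A$.

In case (Sad), normalize the left eigenvector $\ell$ as stated. The space $\{p=-(\ell\cdot x)\ell\}$ is invariant for the linearization at $(s,0)$. The induced matrix $DF(s)-H_{pp}\ell\ell^T$ has the eigenvalues of $DF(s)$, with $\mu$ replaced by $-\mu$. So this is the stable space, and we obtain $W$ with $\nabla^2W(s)=\ell\ell^T$.

The graph of $-\nabla W$ contains $(x,0)$ for every $x$ in the local stable hypersurface of $F$. Thus $W$ and $\nabla W$ vanish on that hypersurface, and $W=\theta^2/2$ with $\theta$ smooth. Orbits starting near $s$ off the hypersurface follow one of the two unstable branches. This gives the last assertion, after choosing the sign of $\theta$. ∎

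Near $s$, the orbits of $v$ that start in $D$ stay in $D$, and they lie in $E^\circ$ at positive times. In case (Sad), this holds because $\{\theta=0\}$ is invariant. In case (Ext), it follows from irreducibility and the bound
$$v_i(x)\ge-Cx_i+\kappa\sum_{k\ne i}DF(0)_{ik}x_k.$$

The next lemma deals with the degeneracy of the rates on the boundary.

**Lemma 6.** *Suppose that $\gamma:[0,T]\to E$ minimizes the action among paths with the same duration and endpoints, and that both endpoints lie in $E^\circ$. Then $\gamma$ stays in $E^\circ$ and is the projection of a solution of Hamilton's equations.*

*Proof.* Let $w_j(t)$ be optimal fluxes for $\gamma$ in (3.1). Let $\gamma'$ be the straight path with the same endpoints, and choose constant fluxes $w'_j\ge0$ for it. Put $\gamma_\varepsilon=(1-\varepsilon)\gamma+\varepsilon\gamma'$ and $w_\varepsilon=(1-\varepsilon)w+\varepsilon w'$.

If $\lambda_j(x)=0$ and $y\in E^\circ$, then $\nabla\lambda_j(x)\cdot(y-x)>0$, by (A1) and concavity of the distance to the boundary. By compactness, $C\lambda_j(\gamma)+\nabla\lambda_j(\gamma)\cdot(\gamma'-\gamma)\ge3\kappa$. So for small $\varepsilon$,
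$$\lambda_j(\gamma_\varepsilon)\ge(1-C\varepsilon)(\lambda_j(\gamma)+\kappa\varepsilon)+\kappa\varepsilon .$$
The log-sum inequality now gives
$$\operatorname{Ent}(w_{\varepsilon,j}|\lambda_j(\gamma_\varepsilon))\le(1-\varepsilon)\Big[\operatorname{Ent}(w_j|\lambda_j(\gamma))-w_j\log\Big(1+\frac{\kappa\varepsilon}{\lambda_j(\gamma)}\Big)\Big]+C\varepsilon(1+w_j).$$
Since the action is finite, $w_j$ is integrable and vanishes a.e. where $\lambda_j(\gamma)=0$. Integrate, use minimality, divide by $\varepsilon$, and apply Fatou's lemma. We obtain $\sum_j\int w_j/\lambda_j(\gamma)\,dt<\infty$, with $0/0=0$.

Let $f$ be an affine function, nonnegative on $E$, that defines a facet. If $j\cdot\nabla f<0$, then $\lambda_j\le Cf$ along $\gamma$, by (A1). Therefore
$$\frac d{dt}f(\gamma)\ge-Cf(\gamma)\sum_j\frac{w_j}{\lambda_j(\gamma)},$$
and $f(\gamma)$ stays positive.

On $E^\circ$, the autonomous Lagrangian $L$ is smooth and superlinear, with $L_{vv}>0$. Its minimizers are therefore smooth extremals [CV]. ∎

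Call a path $\gamma:[0,\infty)\to E$ *calibrated* if its action on every interval equals the decrease of $U$ over that interval.

There is a calibrated path from every point. To obtain one, continue nearly optimal paths to $E\setminus D$ by the flow and take a limit, using (L1) and (L5). By the same facts, calibrated paths with convergent starting points have calibrated subsequential limits.

Along a calibrated path, $U$ and $V+U$ are nonincreasing. Also $U>0$ on $D$. Otherwise some calibrated path would be an orbit tending to $c$ with $U=0$ along it, contradicting $S\ge\delta_0$.

**Lemma 7.** *There is an open neighbourhood $O$ of $s$ in $\mathbb R^d$, forward invariant under $v$, such that $U=W$ on $O\cap D$. The only calibrated path from a point of $O\cap D$ is its $v$-orbit.*

*Proof.* Following $v$ gives $U\le W$. The compact sets $\{y\in\overline D:U\le\eta,\ V\le S+\eta\}$ decrease to $\{s\}$ as $\eta\downarrow0$. So a calibrated path $\gamma$ from a point $x\in D$ close to $s$ stays near $s$ for as long as it stays in $D$.

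By (L3), $\gamma$ approaches $\partial D$ from within $D$ along some sequence of times, and $W(\gamma)\to0$ along that sequence. By (L4), $U(x)\ge W(x)$, and equality forces $\dot\gamma=v(\gamma)$. ∎

**Proposition 8.** *There is an open set $\Omega_0\subset D\cap E^\circ$ containing $M$ on which $U$ is smooth and $H(x,-\nabla U)=0$. It is forward invariant under $v=H_p(x,-\nabla U)$, and its $v$-orbits converge to $s$. On $M$ we have $\nabla U=-\nabla V$, $v=u$ and $v\cdot\nabla V>0$.*

*Proof.* Call a calibrated path *good* if it starts in $E^\circ$ and enters $O\cap D$. By Lemmas 6 and 7, a good path is an extremal in $D\cap E^\circ$ that converges to $s$. Put
$$\Omega_0=\{\gamma(t):\gamma\text{ good},\ t>0\}.$$
Fix $x_0=\gamma(t_0)\in\Omega_0$, and choose $T>t_0$ with $y_0=\gamma(T)\in O$.

*Uniqueness.* Any calibrated path from $x_0$, appended to $\gamma|_{[0,t_0]}$, is calibrated. It is therefore a smooth extremal for as long as it stays in $E^\circ$. By uniqueness for Hamilton's equations, it coincides with $\gamma$.

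*No conjugate point.* Let $\Pi(y)$ be the position reached from $(y,-\nabla W(y))$ by running Hamilton's equations backwards for time $T-t_0$. We claim that $D\Pi(y_0)$ is invertible.

The path $\gamma|_{[0,T]}$ locally minimizes $\mathcal I+W(\text{endpoint})$ with its initial point fixed. So the second variation is nonnegative. A nonzero vector in $\ker D\Pi(y_0)$ would give a nonzero Jacobi field on $[t_0,T]$ that vanishes at $t_0$ and satisfies the natural boundary condition at $T$. Extended by zero to $[0,t_0]$, this field has zero second variation, so it minimizes the second variation. It is then $C^1$, because $L_{vv}>0$. Hence it vanishes identically, a contradiction.

*Smoothness.* By uniqueness and compactness, a calibrated path from a point $x$ near $x_0$ is, at time $T-t_0$, at a point $y$ near $y_0$. This path is good, so $x=\Pi(y)$. Thus $y$ depends smoothly on $x$. So does $U(x)$, which is $W(y)$ plus the action of that extremal.

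We have $L(x,\xi)\ge-\nabla U(x)\cdot\xi$ for all $\xi$, with equality at the initial velocity of the calibrated path. So $H(x,-\nabla U)=0$, and that velocity is $v(x)$. By (L4), the path can be extended slightly backwards along $v$ and remains calibrated. Therefore $\Omega_0$ is open.

*The set $M$.* Let $x\in M$, and let $x'$ lie on its backward $u$-orbit. Then
$$U(x')\le V(x)-V(x')+U(x)=S-V(x')\le U(x').$$
So the orbit from $x'$ to $x$, followed by a calibrated path from $x$, is calibrated. Along this path $V\le S$ and $U\le U(x')<S$, so it avoids a neighbourhood of $c$. By (L3) it approaches $\partial D$ from within $D$, and it can do so only at $s$. Hence it is good, and $x\in\Omega_0$. Finally, $V+U$ is minimal at $x$, so $\nabla U=-\nabla V$ there. ∎

Put $\Omega=\Omega_0\cup O$. Extend $W$ to $\Omega$ by setting $W=U$ on $\Omega_0$. In case (Sad), extend $\theta$ by $-\sqrt{2U}$, and take $O$ disjoint from $B$. Then (T1) applies to $v$ on $\Omega$. Note that $c\notin\Omega$, since otherwise $\nabla U(c)=0$ and $v(c)=0$.

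## 5. Approximate solutions

Taylor's formula gives, locally uniformly and to all orders,
$$e^{nV}\mathcal L^*(ye^{-nV})\sim\sum_{k\ge0}n^{-k}\mathcal T_k^*y,\qquad e^{nW}\mathcal L(ye^{-nW})\sim\sum_{k\ge0}n^{-k}\mathcal T_ky.$$
The $\mathcal T_k^*$ and $\mathcal T_k$ are differential operators with smooth coefficients. With $f_U$ defined on $\Omega$ using $W$, the leading ones are
$$\mathcal T_0^*=-u\cdot\nabla-f_V,\qquad\mathcal T_0=v\cdot\nabla-f_U.$$

**Near $c$.** There are smooth $a_0=a,a_1,\dots$ such that
$$\psi=e^{-nV}\sum_{k<K}n^{-k}a_k\quad\text{satisfies}\quad\mathcal L^*\psi=O(n^{-K})\psi.\tag{5.1}$$
Indeed, $\mathcal T_0^*a=0$. Suppose inductively that $\mathcal L^*\psi=n^{-K}e^{-nV}(f+O(1/n))$. Take a smooth cutoff $\chi$ equal to $1$ near $c$. Then $\int\chi\,\mathcal L^*\psi\,dx=\int\psi\,\mathcal L\chi\,dx$ is exponentially small, so Laplace's method forces $f(c)=0$. Now (T1) solves $\mathcal T_0^*a_K=-f$.

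**On $\Omega$.** For every $K$ we construct $\tilde h$ such that, on compact subsets and for large $n$,
$$\tilde h>0,\qquad\mathcal L\tilde h=O(n^{-K})\tilde h.\tag{5.2}$$
On compact subsets of $\Omega\cap D$ it will have an expansion with smooth coefficients,
$$\tilde h=\epsilon_ne^{-nU}(b+b_1/n+\cdots).\tag{5.3}$$

*Case (Ext).* Every $\mathcal T_ky$ vanishes at $0$, because the rates do. So (T1) solves the successive equations for $\tilde h=e^{-nW}\sum_{k<K}n^{-k}b_k$, with $b_0=b$ and $\tilde h(0)=1$.

*Case (Sad).* Let $\Phi$ and $\varphi$ be the standard normal distribution function and density. Take
$$\tilde h=\Phi(\sqrt n\theta)+n^{-1/2}\varphi(\sqrt n\theta)\sum_{k<K}n^{-k}\alpha_k.$$
With $\Delta_j=n(\theta(x+j/n)-\theta(x))$, we have
$$\mathcal L\,\Phi(\sqrt n\theta)=\sqrt n\,\varphi(\sqrt n\theta)\sum_j\lambda_j\int_0^{\Delta_j}e^{-\theta t-t^2/2n}\,dt.\tag{5.4}$$
The sum has an expansion in powers of $1/n$ with smooth coefficients. Its leading term is $-H(x,-\nabla W)/\theta=0$ where $\theta\neq0$, so it vanishes everywhere by continuity.

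The $\alpha_k$ must therefore solve equations $\mathcal T_0\alpha_k=f_k$, with $f_k$ smooth and determined by the earlier terms. Since $f_U(s)=\mu>0$, (T1) solves them. This gives $\mathcal L\tilde h=O(n^{-K-1/2})\varphi(\sqrt n\theta)$.

On $\{\theta<0\}$, the expansion of Mills' ratio gives (5.3) with leading coefficient $b=|\theta|^{-1}+\alpha_0$, and hence $\mathcal T_0b=0$. Since $|\theta|b\to1$ at $s$, this $b$ is positive and equals the limit in Section 2.

Write $\theta_-=\max(-\theta,0)$. Then $n^{-1/2}(\varphi/\Phi)(\sqrt n\theta)=\theta_-+O(n^{-1/2})$. Consequently
$$\tilde h/\Phi(\sqrt n\theta)\to1+\theta_-\alpha_0>0\tag{5.5}$$
locally uniformly on $\Omega$, and (5.2) follows.

## 6. Proof of Theorem 2

This section uses only the local solution $V=V_0$ of Lemma 5(i).

**Lemma 9.** *Let $Y$ be $X$, or a chain with jumps $-j/n$ at rates $n(\lambda_je^{j\cdot\nabla V}+O(1/n))$. Let $0<\delta'<\delta''<\delta_0$, and let $\sigma$ be the time at which $Y$ hits $c_n$ or leaves $N_{\delta''}$. There is $m$, depending only on the $\lambda_j$, such that $\sup_x\mathbb E_x\sigma\le n^m$ for large $n$. From $N_{\delta'}$, w.o.p. $\sigma\le n^{m+1}$ and $Y_\sigma=c_n$.*

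*Proof.* Let $\mathcal G$ be the generator of $Y$, and put $r=\sqrt n|x-c_n|$. The limiting drift is $F$ or $-u$, and the jump covariance is uniformly positive definite. Lemma 5 and Taylor's formula give
$$\mathcal G(nV)\le C-\kappa r^2,\qquad\mathcal G\,r^{-m}\ge m\,r^{-m-2}(\kappa m-C-Cr^2).$$
The second bound holds when $n|x-c_n|\ge R_m$ for a suitable $R_m$, because the Taylor remainder is $O_m(r^{-m-2}/(n|x-c_n|))$. For large $n$, the constants $\kappa,C$ depend neither on $m$ nor on the $O(1/n)$ terms.

Choose $r_0$ with $C-\kappa r_0^2\le-2$, and put $f=nV-r_0^{m+2}r^{-m}$. For large $m$,
$$\mathcal Gf\le\begin{cases}C-m,&r\le r_0,\\-2,&r_0\le r\le2r_0,\\-2+Cmr_0^22^{-m},&r\ge2r_0.\end{cases}$$
So $\mathcal Gf\le-1$. Also $|f|=O(n^{m/2})$ at lattice points other than $c_n$. Thus $Y$ exits, or comes within $R_m/n$ of $c_n$, in mean time $O(n^{m/2})$.

From there, a bounded number of prescribed jumps leads to $c_n$, with probability bounded below. Repeating gives the bound on $\mathbb E_x\sigma$. The last claim follows from (P3), and from (P2) applied to $V$. ∎

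Take $5\delta<\delta_0$. We first prove that, uniformly on $N_{4\delta}$,
$$g(x)\le e^{-nV(x)+o(n)}.\tag{6.1}$$
Let $f=e^{n(1-\varepsilon)V}$. By strong convexity of $H$, we have $\mathcal Lf\le(C-\kappa_\varepsilon nV)f\le C_\varepsilon$. By Dynkin's formula and Lemma 9, an excursion reaches $\{V\ge t\}$, for $t\le4\delta$, with probability at most
$$C_\varepsilon n^me^{-n(1-\varepsilon)t}.\tag{6.2}$$
Let $G_x$ be the expected time spent at $x$ before the excursion ends, starting from $x$. It is finite, and Lemma 9 gives $G_x\le n^m+G_x/2$. This proves (6.1).

Now apply (P4) to $\mathcal L^*$, $g$ and the function $\psi$ of (5.1). Use the lattice points of $N_{3\delta}\setminus\{c_n\}$, where $\mathcal L^*g=0$, and take $T=n^{m+1}$. The transformed chain is of the second kind in Lemma 9, so from $N_{2\delta}$ it stops at $c_n$ w.o.p.

On the exceptional event, $g/\psi\le e^{o(n)}$ by (6.1), whereas $(g/\psi)(c_n)\asymp1/n$. Hence
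$$(g/\psi)(x)=(g/\psi)(c_n)\,\big(1+O(n^{m+1-K})\big)\qquad\text{on }N_{2\delta}.$$
By (T2) and Laplace's method, $(2\pi n)^{-d/2}\sum_{N_{2\delta}}\psi$ has an expansion in powers of $1/n$ with leading term $1$. Since $K$ is arbitrary, Theorem 2 follows after redefining $a_1,a_2,\dots$. ∎

## 7. The probability of escape

Let $\tau_c$ be the hitting time of $c_n$, and put $h(x)=\mathbb P_x(\tau<\tau_c)$.

**Lemma 10.** *Uniformly on compact subsets of $E$, $h\le e^{-nU+o(n)}$.*

*Proof.* Fix a compact set $Q\supset N_{\delta_0}$ and a small $\varepsilon>0$. Take $R>S+\max_QV$, and put $Q'=\{U\ge\varepsilon,\ V\le R\}$. This is a compact subset of $D$. Let $p(x)$ be the probability of leaving $Q'$ before entering $N_{\varepsilon/3}$.

A path from $x\in Q$ to $\{U\le\varepsilon\}\cup\{V\ge R\}$ costs at least $U(x)-\varepsilon$. By (L3), staying in $Q'\cap\{V\ge\varepsilon/3\}$ for a large fixed time costs more than $S$. So (L2) gives $p\le e^{-n(U-2\varepsilon)}$ on $Q$ for large $n$.

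Put $h^*=\max_{N_{\varepsilon/3}}h$, so that $h\le p+h^*$. On $N_\varepsilon$ we have $U\ge S-\varepsilon$. By Lemma 9,
$$h^*\le\tfrac12\max_{N_\varepsilon}h\le\tfrac12\big(e^{-n(S-3\varepsilon)}+h^*\big).$$
Since $U\le S$, it follows that $h\le2e^{-n(U-3\varepsilon)}$ on $Q$. ∎

**Proposition 11.** *If $K>3$ and $\tilde h$ is as in (5.2), then $h=\tilde h\,(1+O(n^{3-K}))$ uniformly on compact subsets $Q$ of $\Omega\cap\overline D$.*

*Proof.* Let $Q_1\subset\Omega$ be a compact neighbourhood of $s$ and of the forward $v$-orbits from $Q$. Define a goal set $Z$. In case (Ext), take $Z=\{0\}$. In case (Sad), take $Z=Q_1\cap\{\theta\ge\rho\}$, with a small $\rho>0$ to be chosen.

On $Z$, both $h$ and $\tilde h$ equal $1+O(e^{-\kappa n})$. In case (Sad) this uses Lemma 5 and (P1). Near $Q_1$ we have $h/\tilde h\le e^{o(n)}$, by Lemma 10 and the form of $\tilde h$.

Let $Y$ have rates $n\lambda_j(x)\tilde h(x+j/n)/\tilde h(x)$. By (P4), it suffices to show that, from $Q$, w.o.p. $Y$ reaches $Z$ by time $n^3$ without leaving $Q_1$.

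*Case (Ext).* The limiting drift is $v$. By (P1), w.o.p. $Y$ reaches $\{\ell\cdot x\le\rho/3\}$ within a fixed time, for any fixed $\rho>0$. For small $\rho$, at nonzero states with $\ell\cdot x\le\rho$, the drift of $\ell\cdot Y$ is
$$\ell\cdot Dv(0)x+O(|x|^2+|x|/n)\le-\kappa|x|\le-\kappa/n.$$
So $Y$ hits $0$ or leaves $\{\ell\cdot x\le\rho\}$ in mean time $O(n)$. Now (P2) and (P3) finish the proof.

*Case (Sad).* By (5.5), the rates are $n(\lambda_je^{\theta_-\,j\cdot\nabla\theta}+o(1))$. The limiting drift $R$ equals $v$ on $\{\theta\le0\}$ and $F$ on $\{\theta\ge0\}$.

Let $y$ be the stable component of $x-s$ for $DF(s)$, measured in a Euclidean norm for which the linear flow contracts. Consider the box
$$\{|\theta|\le\rho,\ |y|\le C_1\rho\}.$$
Since $R=F+O(|\theta|)$, we have $R\cdot\nabla|y|\le-\kappa|y|+C|\theta|+C|y|^2$. Choose $C_1$ large and then $\rho$ small. In the box, $R\cdot\nabla|y|<0$ where $|y|\ge C_1\rho/2$, and $R\cdot\nabla\theta>0$ where $\theta\le-\rho/2$.

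By (P1), w.o.p. $Y$ reaches the concentric box of one third the size within a fixed time. By (P2), w.o.p. it cannot then leave the full box before time $n^3$, except into $Z$.

It remains to bound the time spent in the box. The calculation leading to (5.4) gives
$$\frac{\tilde h(x+j/n)}{\tilde h(x)}=1+\frac{\varphi(\sqrt n\theta)}{\sqrt n\,\tilde h(x)}\big(\Delta_j+O(|\theta|+1/n)\big).$$
The function $F\cdot\nabla\theta$ vanishes on $\{\theta=0\}$, so it equals $(\mu+O(\rho))\theta$ in the box. Also $\sum_j\lambda_j\Delta_j^2=2\mu+O(\rho+1/n)$. With $z=\sqrt n\theta$, the drift of $\theta(Y)$ is therefore
$$\frac\mu{\sqrt n}\Big[(1+\eta_1)z+(2+\eta_2)\frac{\varphi(z)}{\Phi(z)}\Big]+O(1/n),\qquad|\eta_i|\le C\rho+o(1).$$
For $z\le0$ we have $\varphi(z)/\Phi(z)\ge\max(|z|,2\varphi(0))$. For $z\ge0$ we have $z+\varphi(z)\ge\kappa$. So the drift is at least $\kappa n^{-1/2}$ when $\rho$ is small. The mean exit time is $O(\sqrt n)$, and (P3) applies. ∎

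**Lemma 12.** *Uniformly on compact subsets of $E$, $\mathbb E_x(\tau\wedge\tau_c)^2\le e^{o(n)}$.*

*Proof.* Let $f=e^{\omega\cdot x}$. By convexity, $\mathcal Lf=nH(x,\omega/n)f\le H(x,\omega)f$. By (A3), the chain is therefore non-explosive and $\mathbb E_xf(X_t)\le f(x)+C$. Moreover, the hitting time $\tau_Q$ of a large compact set $Q$ satisfies $\mathbb E_xe^{\tau_Q}\le f(x)$.

We claim that, for every $\varepsilon>0$ and large $n$,
$$\mathbb P_x(\tau\wedge\tau_c\le n^{m+2})\ge e^{-\varepsilon n}\qquad\text{on }Q.$$
By compactness, it suffices to prove this near each point of $Q$. If the orbit of that point converges to $c$ or enters $\operatorname{int}B$, use (P1) and Lemma 9.

In case (Ext), the only remaining point is $0$. Near $0$, each jump is a death with probability bounded below, and the total rate at nonzero states is bounded below. From within distance $\eta$, a run of $O(\eta n)$ deaths reaches $0$. This run has probability at least $e^{-C\eta n}$ and takes mean time $O(n)$.

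In case (Sad), the remaining orbits have a limit point $z\in\partial D\cap E^\circ$. By (P1), the chain comes within $\eta$ of $z$. Then $O(\eta n)$ prescribed jumps, of total probability at least $e^{-C_z\eta n}$, take it next to a fixed point of $D$. From there (P1) and Lemma 9 apply. Taking $\eta$ small proves the claim.

Now make repeated trials, each consisting of running for time $n^{m+2}$ and then returning to $Q$. The trial lengths have conditional second moments $O(n^{2m+4})$. Minkowski's inequality gives $\|\tau\wedge\tau_c\|_2\le Cn^{m+2}e^{\varepsilon n}$. ∎

## 8. Proof of Theorem 1

Let $\zeta$ be the length of an excursion from $c_n$, and let $p_n$ be the probability that it ends in $B$. Then $\mathbb E\zeta=\sum_xg(x)\ge\kappa/n$, and
$$p_n=g(c_n)\,\mathcal Lh(c_n),\qquad T_n=\mathbb E\zeta/p_n,$$
the latter by Wald's identity. By (6.2) and Lemma 12, the mass of $g$ outside $N_{2\delta}$ is exponentially small. So $\pi=g/\mathbb E\zeta$ has the expansion of Theorem 2.

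Let $\chi$ vanish at $c_n$ and equal $1$ outside $N_{2\delta}$. On $N_{2\delta}\setminus\{c_n\}$ we have $\mathcal Lh=\mathcal L^*\pi=0$, and $h(c_n)=0$. Summing $(1-\chi)(\pi\mathcal Lh-h\mathcal L^*\pi)$ over the lattice gives the exact identity
$$\frac1{T_n}=\sum_x\pi(x)\sum_jn\lambda_j(x)\,h(x+j/n)\,\big[\chi(x+j/n)-\chi(x)\big].\tag{8.1}$$
We take $\chi=\chi_0((V-\delta)/w)$, where $\chi_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

**(a)** Let $w=n^{-3/4}$. Only the layer $|V-\delta|\le2w$ contributes to (8.1). Choose $\Sigma'$ with closure in $\Omega_0\cap\{v\cdot\nabla V>0\}$, and put $\Psi=V+U-S\ge0$.

By Lemma 10, the points whose projection onto $\Sigma$ lies outside $\Sigma'$ contribute $O(e^{-n(S+\kappa)})$. At the other points, Theorem 2, Proposition 11 and (5.3) show that the summand equals
$$\epsilon_n(2\pi n)^{-d/2}e^{-nS}\,a\,b\,e^{-n\Psi}\big[v\cdot\nabla\chi+O(n^{-1}w^{-2})\big].\tag{8.2}$$

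Since $|\nabla\Psi|^2\le C\Psi$, the function $\sqrt\Psi$ is Lipschitz there. Let $|x-y|\le Cw$. If $\Psi(y)\le n^{-3/4}$, then $n|\Psi(x)-\Psi(y)|=O(n^{-1/8})$. Otherwise $e^{-n\Psi}$ is at most $e^{-n^{1/4}/2}$ at both points.

We may therefore replace $ab\,e^{-n\Psi}$ by its value at the projection onto $\Sigma$, and the lattice sum by $n^d$ times an integral. The coarea formula then gives (a). The error term in (8.2), like the variation of $v\cdot\nabla\chi$ over a lattice cell, has relative size $O(1/(nw))=o(1)$. The additive errors are negligible, because $\int_{\Sigma'}e^{-n\Psi}\,d\Sigma\ge\kappa n^{-(d-1)/2}$.

**(b)** The function $\Psi$ vanishes along instantons. So at $x\in M$, the kernel of $\nabla^2\Psi$ is spanned by $v(x)$. The Hessian of $\Psi|_\Sigma$ is then positive definite, with determinant
$$\det{}'\nabla^2\Psi\cdot\Big(\frac{v\cdot\nabla V}{|v|\,|\nabla V|}\Big)^2.$$
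Thus $M$ is finite, and Laplace's method in (a) gives the leading term.

For the expansion, use (8.1) with a small *fixed* $w$. By the implicit function theorem, the zeros of $\Psi$ in the layer form finitely many instanton arcs, with nondegenerate transverse Hessians. Away from these arcs, Lemma 10 applies. Near them, the summand is $\epsilon_n(2\pi n)^{-d/2}e^{-n(S+\Psi)}$ times a complete expansion in $1/n$ with smooth coefficients. Now (T2) and Laplace's method in the transverse variables give the result.

**(c)** For analytic rates, the invariant manifolds in Lemma 5 and the Hamiltonian flow are analytic. So $\Sigma$ and $\Psi$ are analytic near the compact set $M$. By resolution of singularities [AGV, Chapter 7], a Laplace integral with an analytic phase of minimum zero and a positive amplitude is asymptotic to $Cn^{-r'}(\log n)^m$, with $r'$ rational. Apply this to (a).

**(d)** By (a) and Lemma 12, $p_n=e^{-nS+o(n)}$ and $\mathbb E\zeta^2\le e^{o(n)}$. Cauchy–Schwarz gives $\mathbb E[\zeta;\zeta=\tau]=o(\mathbb E\zeta)$. Also $\mathbb E\zeta^2=o(T_n\mathbb E\zeta)$. For $z>0$, renewal therefore gives
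$$\mathbb E_{c_n}e^{-z\tau/T_n}=\frac{\mathbb E[e^{-z\zeta/T_n};\zeta=\tau]}{1-\mathbb E[e^{-z\zeta/T_n};\zeta<\tau]}=\frac{p_n(1+o(1))}{p_n(1+z+o(1))}\longrightarrow\frac1{1+z}.$$

For other starting points, split the path at $\tau\wedge\tau_c$. In particular,
$$\mathbb E_x\tau=\mathbb E_x(\tau\wedge\tau_c)+(1-h(x))T_n.\tag{8.3}$$
On compact subsets of $D$, $h$ is exponentially small by Lemma 10. In case (Ext), $h(z/n)\to\prod_iq_i^{z_i}$ by Proposition 11. With Lemma 12, this proves the claims about fixed starting points.

In case (Ext) with $E$ bounded, the same two results give $1-h\ge\kappa$ off $0$. Put $t=e^{nS/2}$, so that $\mathbb P_\nu(\tau>t)\ge\kappa$. Quasi-stationarity and Dynkin's formula give
$$\mathbb P_\nu(\tau>t)\,\nu(h)=\mathbb E_\nu[h(X_t);\tau>t]\le\mathbb P_\nu(\tau\wedge\tau_c>t)+t\,\mathcal Lh(c_n).$$
The right side is exponentially small. Integrating (8.3) against $\nu$ completes the proof. ∎

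## 9. Proofs of the corollaries

### Corollary 3

Conditions (A1) and (A3) are clear. By [LY], there is an equilibrium $c\in E^\circ$ attracting $E\setminus\{0\}$. The matrix $DF(c)$ has nonnegative off-diagonal entries, and $(DF(c)c)_i=-c_i(\beta c)_i<0$. So it is Hurwitz, and (A2) and (Ext) hold. It remains to prove the rank condition, which we do by a Perron–Frobenius argument.

Let $(x_t,p_t)$ be an instanton with its momentum, where $x_0\in M$, and put $y_i=1-e^{p_i}$. Hamilton's equations give
$$-\dot y_i=e^{p_i}\sum_k\beta_{ki}(m_k-x_k)y_k-\big(e^{p_i}(\beta x)_i+\varrho_i\big)y_i.$$
Viewed as a linear system, this preserves positivity backwards in time. Since $y_i\to1-q_i>0$ as $t\to\infty$, we have $y_i>0$ for all $t$. Along the instanton, therefore:

* $H_{x_ix_k}=\beta_{ik}y_i+\beta_{ki}y_k\ge0$, with strict inequality when $i=k$.
* $H_{pp}$ is diagonal and positive.
* $A=(H_{p_ix_k})$ is irreducible with nonnegative off-diagonal entries.

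The limits $DF(c)$ and $\hat A$ of $A$ are Hurwitz. So its propagator $\mathcal R(t,r)$, for $t>r$, has positive entries and decays exponentially in $t-r$.

Let $P=\nabla^2V(x_t)$ for $t<0$ and $P=-\nabla^2U(x_t)$ for $t>0$. Differentiating the Hamilton–Jacobi equation twice gives
$$\dot P+H_{xx}+A^TP+PA+PH_{pp}P=0.\tag{9.1}$$
For an exponentially decaying $\eta:\mathbb R\to\mathbb R^d$, put
$$\xi(t)=\int_{-\infty}^t\mathcal R(t,r)H_{pp}\eta\,dr,\qquad\mathcal Q(\eta)=\int_{\mathbb R}(\eta\cdot H_{pp}\eta-\xi\cdot H_{xx}\xi)\,dt.$$
Differentiating $\xi\cdot P\xi$ and using (9.1), we find
$$\mathcal Q(\eta)=\xi(0)\cdot\nabla^2\Psi(x_0)\xi(0)+\int_{\mathbb R}(\eta-P\xi)\cdot H_{pp}(\eta-P\xi)\,dt\ \ge0.\tag{9.2}$$

Suppose that $\ker\nabla^2\Psi(x_0)$ has dimension at least two. Choose a nonzero $\xi(0)$ in it with $\xi_1(0)=0$. Solve $\dot\xi=(A+H_{pp}P)\xi$ and put $\eta=P\xi$. This equation linearizes $u$ for $t<0$ and $v$ for $t>0$, so $\xi$ and $\eta$ decay exponentially at both ends. By (9.2), $\mathcal Q(\eta)=0$.

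Let $\eta'_i=|\eta_i|$, with corresponding $\xi'$. Then $\xi'_i\ge|\xi_i|$ for every $i$. Moreover $\xi'_1(0)>0=\xi_1(0)$, because $\eta$ cannot vanish identically on $(-\infty,0)$. Passing from $\eta$ to $\eta'$ leaves $\int\eta\cdot H_{pp}\eta$ unchanged and strictly increases $\int\xi\cdot H_{xx}\xi$. Hence $\mathcal Q(\eta')<0$, contradicting (9.2).

The kernel contains $v(x_0)$, so it is exactly one-dimensional. ∎

### Corollary 4

Only the strict minimality of $V$ at $s$ needs proof. Every orbit from $\partial D$ converges to $s$, so $V\ge V(s)=S$ on $\partial D$. Suppose that $x\in\partial D$ and $V(x)=S$.

Take nearly optimal paths from $c$ to $x$, extended backwards by the constant $c$. By (L1) and (L5), they have a limit $\gamma:(-\infty,0]\to\{V\le S\}$ that ends at $x$ and whose action on each interval equals the increment of $V$. Continue $\gamma$ by the orbit of $x$, along which $V=S$. The whole path is minimizing on each interval.

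Its total action is finite, so by (L1) its limit set at $-\infty$ is forward invariant under the flow. That set therefore contains one of $c,c',s$. Hence $\gamma(t)\in E^\circ$ for arbitrarily large positive and negative $t$. By Lemma 6, $\gamma$ solves Hamilton's equations. Its momentum vanishes for $t>0$, hence for all $t$, so $\gamma$ is an orbit of $F$.

This orbit converges to $s$, so it cannot pass close to $c$ or $c'$. It therefore passes arbitrarily close to $s$ before reaching $x$. But an orbit that starts very close to $s$ and converges to $s$ lies on the local stable manifold, and so stays close to $s$. Thus $x=s$. ∎

## References

[AD] H. Andersson, B. Djehiche, A threshold limit theorem for the stochastic logistic epidemic, *J. Appl. Probab.* 35 (1998).

[AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps II*, Birkhäuser, 1988.

[AM] M. Assaf, B. Meerson, WKB theory of large deviations in stochastic populations, *J. Phys. A* 50 (2017).

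[BC] F. Ball, D. Clancy, Asymptotic persistence time formulae for multitype birth–death processes, *J. Appl. Probab.* 60 (2023).

[BLM] J.-F. Bony, D. Le Peutrec, L. Michel, Eyring–Kramers law for Fokker–Planck type differential operators, *J. Eur. Math. Soc.*

[BLX] A. D. Barbour, M. J. Luczak, A. Xia, Multivariate approximation in total variation I, II, *Ann. Probab.* 46 (2018).

[BR] F. Bouchet, J. Reygner, Generalisation of the Eyring–Kramers transition rate formula to irreversible diffusion processes, *Ann. Henri Poincaré* 17 (2016).

[CCM1] J.-R. Chazottes, P. Collet, S. Méléard, Sharp asymptotics for the quasi-stationary distribution of birth-and-death processes, *Probab. Theory Related Fields* 164 (2016).

[CCM2] J.-R. Chazottes, P. Collet, S. Méléard, On time scales and quasi-stationary distributions for multitype birth-and-death processes, arXiv:1702.05369.

[Cl] D. Clancy, Persistence time of SIS infections in heterogeneous populations and networks, arXiv:1707.03212.

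[CMM] P. Collet, S. Martínez, S. Méléard, Threatening excursions in large population quasi-stationary birth and death systems, arXiv:2607.00753.

[CV] F. H. Clarke, R. B. Vinter, Regularity properties of solutions to the basic problem in the calculus of variations, *Trans. Amer. Math. Soc.* 289 (1985).

[Da] M. V. Day, Recent progress on the small parameter exit problem, *Stochastics* 20 (1987).

[DD] M. V. Day, T. A. Darden, Some regularity results on the Ventcel–Freidlin quasi-potential function, *Appl. Math. Optim.* 13 (1985).

[DEW] P. Dupuis, R. S. Ellis, A. Weiss, Large deviations for Markov processes with discontinuous statistics, I: General upper bounds, *Ann. Probab.* 19 (1991).

[HYZ] T. Hou, K. Yan, D. Zhou, Quasi-stationary distributions and sharp metastable asymptotics for birth–death processes with a strong Allee effect, arXiv:2609.31807.

[LaS] C. Landim, I. Seo, Metastability of non-reversible random walks in a potential field, the Eyring–Kramers transition rate formula, arXiv:1605.01009.

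[LeS] J. Lee, I. Seo, Non-reversible metastable diffusions with Gibbs invariant measure I, arXiv:2008.08291.

[LMN] D. Le Peutrec, L. Michel, B. Nectoux, Eyring–Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case, preprint.

[LY] A. Lajmanovich, J. A. Yorke, A deterministic model for gonorrhea in a nonhomogeneous population, *Math. Biosci.* 28 (1976).

[Mi] T. Mikami, Asymptotic analysis of invariant density of randomly perturbed dynamical systems, *Ann. Probab.* 18 (1990).

[MSV] P. Metzner, C. Schütte, E. Vanden-Eijnden, Transition path theory for Markov jump processes, *Multiscale Model. Simul.* 7 (2009).

[SB1] S. N. Socoll, A. D. Barbour, Translated Poisson approximation to equilibrium distributions of Markov population processes, arXiv, February 2009.

[SB2] S. N. Socoll, A. D. Barbour, Local limit approximations for Markov population processes, arXiv:0902.0886.

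[SW] A. Shwartz, A. Weiss, *Large Deviations for Performance Analysis*, Chapman & Hall, 1995.
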